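# Crossings help: a counterexample to L. Fejes Tóth's covering conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** L. Fejes Tóth proved in 1950 that a covering of the plane by non-crossing congruent copies of a convex disc $K$ has density at least $|K|/h(K)$, where $h(K)$ is the largest area of a hexagon in $K$. He conjectured that the non-crossing hypothesis is unnecessary. In particular, no covering by congruent copies of a centrally symmetric convex disc should be thinner than its best lattice covering. We disprove both statements with an explicit centrally symmetric decagon.

## 1. Introduction

A *convex disc* is a compact convex subset of $\mathbb R^2$ with non-empty interior. Write $|K|$ for its area and $h(K)$ for the largest area of a convex polygon in $K$ with at most six vertices. Let $\vartheta(K)$ be the infimum of the densities of coverings of the plane by congruent (that is, isometric) copies of $K$. Let $\vartheta_L(K)$ be the same infimum over lattice coverings. Two discs $K,K'$ *cross* if both $K\setminus K'$ and $K'\setminus K$ are disconnected.

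### Previous results

We use two classical theorems.

**Theorem A** (L. Fejes Tóth [7]; see also Bambah and Rogers [1]). *If $n$ pairwise non-crossing congruent copies of $K$ cover a convex hexagon $X$, then $n\ge |X|/h(K)$. Every covering of the plane by such copies has density at least $|K|/h(K)$.*

**Theorem B** (Dowker [4]). *If $K=-K$, then $h(K)$ is attained by a hexagon, possibly degenerate, that is symmetric about the origin.*

Translates do not cross, and a centrally symmetric hexagon tiles by a lattice. Hence

$$\vartheta_L(K)=|K|/h(K)\qquad\text{if }K=-K. \tag{1}$$

The packing analogue of Theorem A needs no extra hypothesis. Removing the hypothesis for coverings is a long-standing problem.

**Conjecture** (L. Fejes Tóth; see [7] and [8, p. 205]).

1. $\vartheta(K)\ge |K|/h(K)$ for every convex disc $K$.
2. In particular, $\vartheta(K)=\vartheta_L(K)$ for every centrally symmetric convex disc $K$.

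The strongest previous results I know concern nearly circular discs. A disc is *$r$-fat* if it lies in a unit circle and contains the concentric circle of radius $r$. Heppes [10] proved the conjecture for $0.8561$-fat ellipses. G. Fejes Tóth [5] proved it for $0.741$-fat ellipses and for all $0.933$-fat discs. In dimensions $d\ge3$, G. Fejes Tóth and W. Kuperberg [6] showed that congruent copies can cover more thinly than any lattice. The planar conjecture is still listed as open in December 2026 [9].

### The new result

**Theorem 1.** *There is a centrally symmetric convex decagon $K$ with*

$$\vartheta(K)\le(1-2\cdot10^{-6})\,\frac{|K|}{h(K)}=(1-2\cdot10^{-6})\,\vartheta_L(K).$$

So both parts of the conjecture are false. By Theorem A, every sufficiently thin covering by copies of this $K$ contains crossings. Section 6 deduces smooth strictly convex counterexamples, and the failure of the finite form of Theorem A when crossings are allowed.

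### Method

We place long copies of a decagon in rows, spaced so that narrow cracks open between neighbours near their ends. Consecutive rows lean in different directions, and the tips of each row lie along the cracks of the next. This is more economical than any lattice covering, but it leaves tiny holes where two cracks cross. All these holes lie along the lines separating the rows.

The way I deal with them resembles the corridor idea of Chung, Iwama, Liao and Ahn [3]. They repair a partition that has broken into fragments along an interface by reallocating the layers of a narrow corridor along that interface. A single piece can then absorb many fragments. Here each layer of a narrow corridor is given to further copies of the decagon, laid lengthwise.

A stretch of the plane then makes all the copies congruent. The device of stretching so that extra copies can serve aligned gaps is due to A. Bezdek and Kuperberg [2] and to G. Fejes Tóth and Kuperberg [6], who used it in higher dimensions. No result of [2], [3] or [6] is needed below.

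## 2. The decagon

Fix

$$L=10^4,\qquad \varepsilon=\frac1{4L},\qquad \mu=100\varepsilon=\frac1{400}.$$

Let $P$ be the convex hull of $\pm v_1,\dots,\pm v_5$, where

$$
\begin{aligned}
v_1&=(-7+\varepsilon,\,-L+7), & v_2&=(-7+49\varepsilon,\,-L+3), & v_3&=(-1,\,-L),\\
v_4&=(7-79\varepsilon,\,-L+3), & v_5&=(7+\varepsilon,\,-L+8).
\end{aligned}
$$

The successive differences of $v_1,\dots,v_5,-v_1,-v_2$ are

$$(48\varepsilon,-4),\ (6-49\varepsilon,-3),\ (8-79\varepsilon,3),\ (80\varepsilon,5),\ (-2\varepsilon,2L-15),\ (-48\varepsilon,4).$$

They turn strictly counterclockwise through a total angle $\pi$. So $P$ is a convex decagon with vertices $v_1,\dots,v_5,-v_1,\dots,-v_5$ in this order.

The decagon of Theorem 1 is

$$K=DP,\qquad D=\begin{pmatrix}1&0\\0&R\end{pmatrix},\qquad R=10^{11}.$$

By affine invariance, $|K|/h(K)=|P|/h(P)$.

**Lemma 2.** $h(P)=28L-106+556\varepsilon$.

*Proof.* A symmetric hexagon with counterclockwise vertices $a,b,c,-a,-b,-c$ has area

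$$F(a,b,c)=\det(a,b)+\det(b,c)+\det(a,c).$$

By Theorem B, $h(P)\le\max_{P^3}F$. Since $F$ is affine in each argument, this maximum is attained at vertices of $P$.

Put $d_{ij}=\det(v_i,v_j)$. If $v_i=(x_i,-L+y_i)$, then $d_{ij}=L(x_j-x_i)+x_iy_j-x_jy_i$. Using $L\varepsilon=1/4$, we get

$$
\begin{aligned}
d_{12}&=40-340\varepsilon, & d_{13}&=6L+\tfrac{27}4,\\
d_{14}&=14L-90+556\varepsilon, & d_{15}&=14L-105+\varepsilon,\\
d_{23}&=6L-\tfrac{37}4, & d_{24}&=14L-74+384\varepsilon,\\
d_{25}&=14L-89+389\varepsilon, & d_{34}&=8L-\tfrac{91}4,\\
d_{35}&=8L-\tfrac{31}4, & d_{45}&=55-635\varepsilon.
\end{aligned}
$$

All ten numbers are positive. If two of the vertices $a,b,c$ agree up to sign, then

$$F\le 2\max d_{ij}=28L-148+768\varepsilon.$$

Otherwise $F\le d_{ij}+d_{jk}+d_{ik}$ for some $i<j<k$. These sums are as follows.

| $ijk$ | sum | $ijk$ | sum |
|---|---|---|---|
| 123 | $12L+37.5-340\varepsilon$ | 145 | $28L-140-78\varepsilon$ |
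| 124 | $28L-124+600\varepsilon$ | 234 | $28L-106+384\varepsilon$ |
| 125 | $28L-154+50\varepsilon$ | 235 | $28L-106+389\varepsilon$ |
| 134 | $28L-106+556\varepsilon$ | 245 | $28L-108+138\varepsilon$ |
| 135 | $28L-106+\varepsilon$ | 345 | $16L+24.5-635\varepsilon$ |

The largest is the entry 134, which is the area of the hexagon with vertices $\pm v_1,\pm v_3,\pm v_4$. ∎

It is convenient to work with the translate $Q=P+(0,L)$, in coordinates $(x,t)$. It occupies the heights $0\le t\le2L$ and is invariant under $(x,t)\mapsto(-x,2L-t)$.

For $3\le t\le 2L-3$, the horizontal section of $Q$ at height $t$ is

$$\bigl[-7+\varepsilon\lambda(t),\ 7-\varepsilon\lambda(2L-t)\bigr], \tag{2}$$

where $\lambda$ interpolates linearly between the values

$$\lambda(3)=49,\qquad\lambda(7)=1,\qquad\lambda(2L-8)=-1,\qquad\lambda(2L-3)=79.$$

The function $\lambda$ is convex and at most $79$. Also $\lambda(6)=13$ and $\lambda(2L-7)=15$.

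We will use the two inclusions

$$[-7+\mu,\,7-\mu]\times[3,\,2L-3]\subset Q, \tag{3}$$

$$[-1-3\mu,\,-1+3\mu]\times\{2\mu\}\subset Q. \tag{4}$$

The first follows from (2). For the second, the two edges at the lowest vertex $(-1,0)$ move sideways by $(6-49\varepsilon)/3$ and $(8-79\varepsilon)/3$ per unit of height, and both numbers exceed $3/2$.

## 3. One row and its cracks

Put

$$c=14-14\varepsilon,\qquad t_0=4+\mu,\qquad t_1=2L-3-\mu,\qquad H=t_1-t_0=2L-7-2\mu.$$

The glide reflection

$$g(x,t)=(x+c,\ 2L+1-t)$$

preserves the slab $S=\mathbb R\times[t_0,t_1]$ and exchanges its two boundary lines. The *row* is the family $Q_j=g^jQ$, $j\in\mathbb Z$. Let $U$ be its union, so that $gU=U$. By the central symmetry of $Q$,

$$(x,t)\in Q_{-1}\iff(-x-c,\ t-1)\in Q. \tag{5}$$

The area of $S$ per member of the row is

$$cH=14(1-\varepsilon)(2L-7-2\mu)>28L-105-28\mu=28L-105.07. \tag{6}$$

By Lemma 2, this exceeds $h(P)$ by more than $0.9$. The remaining task is to cover $S\setminus U$ at a smaller cost.

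Define two thin rectangles

$$
\begin{aligned}
C_-&=\{(x,t): |x+7|\le80\varepsilon,\ t_0\le t\le7\},\\
C_+&=\{(x,t): |x-7|\le80\varepsilon,\ t_0\le t\le8\}.
\end{aligned}
$$

**Lemma 3.** $S\setminus U\subset\bigcup_{j\in\mathbb Z}g^j(C_-\cup C_+)$.

*Proof.* Let $z\in S\setminus U$. The horizontal line through $z$ meets each $Q_j$ in a non-empty interval $I_j$, and $I_{j+2}=I_j+2c$. Take the least $j$ for which $I_j$ lies to the right of $z$. Then $I_{j-1}$ lies to the left of $z$.

The map $g$ preserves left-to-right order on horizontal lines. After applying $g^{-j}$, we may therefore assume that $z=(x,t)$ lies between $Q_{-1}$ and $Q_0$. By (2) and (5),

$$\varepsilon\bigl(14-\lambda(t-1)\bigr)<x+7<\varepsilon\lambda(t).$$

It follows that

$$-65\varepsilon<x+7<79\varepsilon\qquad\text{and}\qquad\lambda(t)+\lambda(t-1)>14.$$

The convex function $\lambda(t)+\lambda(t-1)$ equals $14$ at $t=7$ and at $t=2L-7$. Hence $t<7$ or $t>2L-7$.

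In the first case $z\in C_-$. In the second case $gz$ has height less than $8$, and its first coordinate lies in $(7-79\varepsilon,\,7+65\varepsilon)$. So $gz\in C_+$. ∎

## 4. Adjacent rows cover each other's cracks

Let $\rho$ be the oblique reflection in the line $t=t_0$ given by

$$\rho(x,\ t_0+s)=(x-2s,\ t_0-s).$$

It is an area-preserving involution, and it commutes with the horizontal translation $g^2$.

**Lemma 4.** *Every point of $C_-\cup C_+$ at height at least $t_0+\mu$ lies in $\rho U$.*

*Proof.* First let $z=(7+\xi,\ t_0+s)\in C_+$, with $|\xi|\le80\varepsilon<\mu$ and $\mu\le s\le4-\mu$. Then

$$\rho z=(7+\xi-2s,\ 4+\mu-s).$$

This point lies on the segment joining $(7+\xi-2\mu,\ 4)$ and $(-1+\xi+2\mu,\ 2\mu)$. The endpoints are in $Q$ by (3) and (4). So $\rho z\in Q_0$.

Now let $z=(-7+\xi,\ t_0+s)\in C_-$, with $|\xi|\le 80\varepsilon$ and $\mu\le s\le3-\mu$. Put $\xi'=14\varepsilon-\xi$, so that $|\xi'|<\mu$. By (5), $\rho z\in Q_{-1}$ if and only if

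$$(-7+\xi'+2s,\ 3+\mu-s)\in Q.$$

This point lies on the segment joining $(-7+\xi'+2\mu,\ 3)$ and $(-1+\xi'-2\mu,\ 2\mu)$. Again the endpoints are in $Q$ by (3) and (4). ∎

Set $\sigma=g\rho$. Explicitly,

$$\sigma(x,\ t_0+s)=(x-2s+c,\ t_1+s).$$

So $\sigma$ raises every height by $H$, and its linear part is a horizontal shear. Since $gU=U$, we have

$$\sigma^{-1}U=\rho U,\qquad\sigma U=g\rho U.$$

**Lemma 5.** *Let $z\in S\setminus U$ have distance at least $\mu$ from both boundary lines of $S$. Then either*

- *$z$ is within distance $4$ of the lower line and $z\in\sigma^{-1}U$, or*
- *$z$ is within distance $4$ of the upper line and $z\in\sigma U$.*

*Proof.* By Lemma 3, $z=g^jz'$ with $z'\in C_-\cup C_+$. The height of $z'$ lies in $[t_0+\mu,\,t_0+4]$, so $z'\in\rho U$ by Lemma 4. The set $\rho U$ is invariant under $g^2$.

If $j$ is even, then $z$ has the same height as $z'$ and lies in $\rho U=\sigma^{-1}U$. If $j$ is odd, then $z$ is within distance $4$ of the upper line and lies in $g\rho U=\sigma U$. ∎

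The rows $\sigma^iU$ become more sheared as $i$ grows. To keep the shear bounded, we start afresh after every $N=1000$ rows. Define

$$\mathcal F=\bigl\{\sigma^iQ_j+(0,kNH):\ 0\le i<N,\ \ j,k\in\mathbb Z\bigr\}.$$

For $n\in\mathbb Z$, the *$n$-th corridor* is the closed horizontal strip centred on the line $t=t_0+nH$. Its height is $8$ if $N$ divides $n$, and $2\mu$ otherwise.

**Proposition 6.**

1. *The family $\mathcal F$ and the corridors together cover the plane.*
2. *$\mathcal F$ is periodic, with $1/(cH)$ members per unit area.*
3. *Each member of $\mathcal F$ is a translate of $GP$, where*
$$G=\begin{pmatrix}1&m\\0&\tau\end{pmatrix},\qquad m\in\mathbb Z,\quad |m|\le2000,\quad\tau=\pm1.$$
4. *Any $N$ consecutive corridors have total height $12.995$.*

*Proof.* For (1), by periodicity it suffices to consider a point $z\in\sigma^iS$, with $0\le i<N$, that lies in no corridor. Suppose $z\notin\sigma^iU$, and apply Lemma 5 to $\sigma^{-i}z$.

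In the first alternative $z\in\sigma^{i-1}U$, and $i\ne0$ because $z$ avoids corridor $0$. In the second, $z\in\sigma^{i+1}U$, and $i\neq N-1$ because $z$ avoids corridor $N$. In both cases $\mathcal F$ covers $z$.

For (2), the family consists of $2N$ orbits of the lattice $2c\,\mathbb Z\times NH\,\mathbb Z$. For (3), the linear part of $\sigma^ig^j$ has the stated form, with $\tau=(-1)^j$ and $m=-2i\tau$. For (4), the total is $8+999\cdot2\mu=12.995$. ∎

## 5. Proof of Theorem 1

Put $\eta=10^{-8}$. Call a set *admissible* if it is a translate of

$$(1+\eta)\,D^{-1}OD\,P$$

for some orthogonal matrix $O$. Every admissible set has area $(1+\eta)^2|P|$. The single linear map $(1+\eta)^{-1}D$ sends every admissible set to a congruent copy of $K=DP$.

We will cover the plane by admissible sets that form finitely many lattice arrangements. The density of such a covering exists and is unchanged by invertible linear maps.

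**Step 1: each member of $\mathcal F$ lies in an admissible set with the same centre.** Let $G$ be as in Proposition 6(3). Put $\gamma=\sqrt{1-m^2/R^2}$ and

$$O=\begin{pmatrix}\gamma&m/R\\-\tau m/R&\tau\gamma\end{pmatrix},\qquad M=D^{-1}OD=\begin{pmatrix}\gamma&m\\-\tau m/R^2&\tau\gamma\end{pmatrix}.$$

The matrix $O$ is orthogonal, and

$$M^{-1}G=\begin{pmatrix}\gamma&m(\gamma-1)\\ m/R^2&\gamma+m^2/R^2\end{pmatrix}.$$

Since $0\le1-\gamma\le m^2/R^2$, every entry of $M^{-1}G-I$ has absolute value at most $2000^3/R^2=8\cdot10^{-13}$. Every $(x,y)\in P$ satisfies $|x|+|y|\le L+8$, and $P\supset[-1,1]^2$. Therefore

$$M^{-1}GP\subset P+[-\eta,\eta]^2\subset(1+\eta)P.$$

So $GP\subset(1+\eta)MP$, as required.

**Step 2: filling the corridors.** By (3), $P$ contains the rectangle $[-6,6]\times[-(L-3),L-3]$. If $O$ is the quarter-turn, then $D^{-1}OD$ is the map $(x,y)\mapsto(-Ry,\,x/R)$. Hence every axis-parallel rectangle of width $2R(L-3)$ and height $12/R$ lies in an admissible set.

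A corridor of height $w$ is covered by $\lceil wR/12\rceil$ layers of these rectangles, placed end to end in each layer. This uses at most

$$\frac{wR/12+1}{2R(L-3)}=\frac{w+12/R}{24(L-3)}$$

admissible sets per unit of horizontal length.

Do this for $N$ consecutive corridors and repeat with vertical period $NH$. We have $12.995+12N/R<13$. So by Proposition 6(4), the corridors need at most

$$\frac{13}{24(L-3)\,NH}$$

admissible sets per unit area.

**Step 3: the density.** By Proposition 6(1), the sets from Steps 1 and 2 cover the plane. Their number per unit area is at most

$$\frac1{cH}\left(1+\frac{13c}{24(L-3)N}\right)<\frac{1+8\cdot10^{-7}}{cH}.$$

By Lemma 2 and (6),

$$\frac{h(P)}{cH}<\frac{279894.0139}{279894.93}<1-3.2\cdot10^{-6}.$$

Applying $(1+\eta)^{-1}D$, we obtain a covering of the plane by congruent copies of $K$ whose density is less than

$$(1+10^{-8})^2\,(1+8\cdot10^{-7})\,(1-3.2\cdot10^{-6})\,\frac{|P|}{h(P)}<(1-2\cdot10^{-6})\,\frac{|K|}{h(K)}.$$

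Together with (1), this proves Theorem 1. ∎

## 6. Consequences

**Corollary 7.** *There is a centrally symmetric, strictly convex disc $K'$ with smooth boundary such that $\vartheta(K')<\vartheta_L(K')$.*

*Proof.* Choose such a disc with $K\subset K'\subset(1+10^{-7})K$. Replacing each copy of $K$ in a covering by the corresponding copy of $K'$ gives $\vartheta(K')/|K'|\le\vartheta(K)/|K|$. Also $h(K')\le(1+10^{-7})^2h(K)$. By (1) and Theorem 1,

$$\frac{\vartheta(K')}{\vartheta_L(K')}=\frac{\vartheta(K')\,h(K')}{|K'|}\le(1+10^{-7})^2(1-2\cdot10^{-6})<1.\qquad∎$$

**Corollary 8.** *Every sufficiently large regular hexagon $X$ can be covered by fewer than $|X|/h(K)$ congruent copies of $K$. Every covering of $X$ by the minimum number of congruent copies of $K$ therefore contains a crossing pair.*

*Proof.* The covering of Section 5 is a finite union of lattice arrangements, with $\nu<1/h(K)$ members per unit area. As $X$ grows, the number of members that meet it is $(\nu+o(1))|X|$. This proves the first statement, and the second follows from Theorem A. ∎

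The constants have not been optimised. The decagon is very elongated, and the covering uses mirror images as well as rotated copies. The argument does not decide the special case of ellipses beyond the range treated in [5].
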